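\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\HF}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\CF}{\widehat{CF}}
\newcommand{\CFK}{\widehat{CFK}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\lra}{\longrightarrow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Gluing formulas in every genus and rank inequalities for Heegaard Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a three-manifold $Y_1$ is obtained from $Y_0$ by replacing a handlebody of any genus with a manifold $M$. We introduce an integer $r(M)$, independent of the position of the handlebody, and show that $\HF(Y_1)$ contains $r(M)$ copies of $\HF(Y_0)$. It follows that a homology cobordism is injective on Floer homology as soon as the spine of one Heegaard handlebody extends across it. This contains the injectivity theorems for ribbon concordances and ribbon homology cobordisms, but it places no restriction on $3$-handles. We apply the formula to degree one maps. We also prove a product inequality for splices along algebraically split links.
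\end{abstract}
\maketitle

\section{Introduction}

The Heegaard Floer homology of Ozsv\'ath and Szab\'o (\cite{OS-3m1,OS-3m2}) and its version for knots (\cite{OS-knot,Ras}) are defined using a diagram of the entire manifold. The definition does not show what happens when one piece of the manifold is exchanged for another. Eftekhary took up this problem in \cite{Eft1}, for two knot complements glued along their boundary tori. Bordered Floer homology (\cite{LOT}) later gave a pairing theorem in every genus. For tori, Hanselman, Rasmussen and Watson (\cite{HRW}) turned the pairing into an intersection number of curves.

The main use of these formulas has been to bound Floer homology from below. For example, a homology sphere containing an incompressible torus has non-trivial Floer homology (\cite{Eft2}, see also \cite{HL,HRW}). Moreover, replacing one side of the torus by a solid torus does not increase the dimension of $\HF$ (\cite[Theorem 1.12]{HRW}). This replacement gives a map of degree one, and Question 1.13 of \cite{HRW} asks whether
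\begin{equation}\label{eq:question}
\dim\HF(Y_1)\geq\dim\HF(Y_0)
\end{equation}
whenever there is a degree one map $Y_1\to Y_0$. Inequalities of this kind were first studied by Karakurt and Lidman, for Seifert homology spheres (\cite{KL}).

A general degree one map replaces a handlebody of high genus, and there is no classification of bordered modules in high genus. The closest earlier results that we know in that setting are the injectivity theorems of Zemke for ribbon concordances (\cite{Zem-ribbon}, see also \cite{MZ}) and of Daemi, Lidman, Vela-Vick and Wong for ribbon homology cobordisms (\cite{DLVW}). Both assume that a certain cobordism has no $3$-handles.

In this paper we determine, in every genus, which replacements of a handlebody always carry the old Floer homology into the new one, compatibly with the action of first homology. All manifolds are smooth, compact, connected and oriented, and the coefficients are $\F=\Z/2\Z$.

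Let $H$ be a handlebody of genus $g$. A \emph{substitute} for $H$ is a three-manifold $M$ together with an identification $\partial M=\partial H$. Form the closed manifold
$$Z=Z(M)=M\cup(-H),$$
and let $d_1,\dots,d_g$ be the core circles of $-H$. Each loop $\gamma\subset Z$ acts on $\HF(Z)$ by an operator $A_\gamma$. We set
$$r(M)=\operatorname{rank}\Big(A_{d_1}\cdots A_{d_g}:\HF(Z)\lra\HF(Z)\Big).$$

\begin{thm}\label{thm:main}
Let $M$ be a substitute for $H$. For every three-manifold $N$ with $\partial N=-\partial H$ there is an injective map
$$\HF(N\cup H)^{\oplus r(M)}\lra\HF(N\cup M)$$
which commutes with the action of $H_1(N)$, and $r(M)$ is the largest integer for which this holds for all $N$. For every knot $K\subset N$ there is also an injective map
$$\HFK(N\cup H,K)^{\oplus r(M)}\lra\HFK(N\cup M,K).$$
\end{thm}

The positivity of $r(M)$ can be established by four-dimensional arguments. We say that a cobordism $W$ from $Y_0$ to $Y_1$ is \emph{supported on a handlebody} if $Y_0=N\cup H$, with $H$ a handlebody, and the inclusion of $N$ extends to an embedding $N\times[0,1]\subset W$ which meets $\partial W$ transversely in $N\times\{0\}\subset Y_0$ and $N\times\{1\}\subset Y_1$. One may take for $N$ a Heegaard handlebody. The condition then says that a single graph, the spine of $N$, is concordant in $W$ to a graph in $Y_1$.

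\begin{thm}\label{thm:spine}
Let $W$ be a $\Z/2\Z$-homology cobordism from $Y_0$ to $Y_1$ which is supported on a handlebody. Then the maps induced by $W$ on $\HF$, $HF^-$ and $HF^+$ are split injective. If $K\subset N$ is a knot, the concordance $K\times[0,1]$ induces an injective map on $\HFK$.
\end{thm}

The attaching spheres of $1$-handles and $2$-handles miss a graph in general position. So every cobordism without $3$-handles is supported on a handlebody, and Theorem~\ref{thm:spine} recovers the injectivity theorems quoted above. The new hypothesis, however, mentions neither handles nor fundamental groups. For instance, it allows an arbitrary concordance of a trivial tangle.

\begin{thm}\label{thm:tangle}
Let $K_0\subset S^3$ be a knot which meets a ball in a trivial tangle $T_0$, with any number of strands. Let $K_1$ be obtained by replacing $T_0$ with a tangle which is smoothly concordant to it, relative to the boundary. Then $\HFK(K_0)$ is a bigraded direct summand of $\HFK(K_1)$. In particular $g(K_0)\leq g(K_1)$.
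\end{thm}

We return to degree one maps. Let $f:Y_1\to Y_0$ have degree one, and let $Y_0=N\cup H$ be a Heegaard splitting. By a theorem of Haken and Waldhausen (\cite{Wal}, see also \cite{RW}), $f$ is homotopic to a map which is a homeomorphism over $N$. Then $Y_1=N\cup M$, where $M=f^{-1}(H)$ is a substitute for $H$. So every degree one map is of the form considered in the next theorem. The \emph{defect} $\delta(M)\in\{0,1,2,\dots,\infty\}$ which appears in it is defined in Section 2, and it also depends only on $M$.

\begin{thm}\label{thm:degree}
Let $f:Y_1=N\cup M\to Y_0=N\cup H$ be a map which is the identity on $N$ and takes $M$ to the handlebody $H$.
\begin{enumerate}
\item If $r(M)>0$ then \eqref{eq:question} holds. This is the case if $M$ is $\Z/2\Z$-homology cobordant to $H$ relative to the boundary. It is also the case if $M$ is the $1/n$-surgery on a knot which can be unknotted in $H$ by changing positive crossings only, and also by changing negative crossings only.
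\item If $Y_0$ and $Y_1$ are integer homology spheres and $N$ is a handlebody, then $\delta(M)$ is finite and
$$\dim\HF(Y_1)\geq\dim\HF(Y_0)-2s,$$
where $s$ is the number of summands $\F[U]/U^k$ of $HF^-(Y_0)$ with $1\leq k\leq\delta(M)$.
\end{enumerate}
\end{thm}

A different argument gives a second family of maps for which \eqref{eq:question} holds, with no condition on $r(M)$.

\begin{thm}\label{thm:link}
Let $L$ be a link with $n$ components in an integer homology sphere, with all linking numbers zero and with longitudes $\lambda_1,\dots,\lambda_n$. Let $Y$ be obtained from the exterior of $L$ by gluing a manifold $N_i$ with torus boundary to the $i$-th boundary component, for each $i$. If the Dehn fillings $Y_i=N_i(\lambda_i)$ are rational homology spheres, then
$$\dim\HF(Y)\geq\prod_{i=1}^n\dim\HF(Y_i).$$
\end{thm}

When $L$ is a boundary link, its exterior maps with degree one onto that of the unlink. Theorem~\ref{thm:link} is then the inequality \eqref{eq:question} for the resulting map $Y\to Y_1\#\cdots\#Y_n$. The case $n=1$ is the pinching theorem of \cite{HRW}.

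We do not settle \eqref{eq:question} for all degree one maps. An example in Section 6 shows that the inequality can fail in an individual $\SpinC$ structure, so the conclusion of Theorem~\ref{thm:spine} does not extend to all such maps.

Finally, taking $M$ to be a second handlebody gives a rigidity statement.

\begin{thm}\label{thm:heegaard}
Suppose that a closed three-manifold $Z$ has a Heegaard splitting of genus $g$, and that $\Lambda^gH_1(Z)$ acts non-trivially on $\HF(Z)$. Then $Z=\#^g(S^1\times S^2)$.
\end{thm}

\section{Construction of the invariants}

We treat three theories at once. For a closed pointed three-manifold $X$, let $C(X)$ denote one of the following complexes:
\begin{itemize}
\item $CF^-(X)$, over the completed ring $R=\F[[U]]$;
\item $\CF(X)=CF^-(X)/U$, over $R=\F$;
\item $\CFK(X,K)$, over $R=\F$, for a fixed knot $K\subset X$.
\end{itemize}
The third is the sutured complex of the exterior of $K$ with two meridional sutures. In that case all loops, homologies and handles lie in the complement of $K$, and $C(Z)$ means $\CF(Z)$ for a manifold $Z$ which does not contain the knot. The groups $HF^-$ are always completed. Equalities of chain maps hold up to $R$-linear chain homotopy.

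We use the following standard properties. For closed manifolds they are proved in \cite{OS-3m1,OS-3m2,OS-4m,OS-graded}, and at the chain level in \cite{Zem-graph,HMZ}. For knots see \cite{Juh,Ni-action,Zem-link,DLVW}.

\medskip
\noindent(P1) A cobordism $W$ from $X$ to $X'$, with a path joining the base points, induces a map $F_W:C(X)\to C(X')$. It is the sum of maps indexed by the $\SpinC$ structures on $W$. These maps satisfy the composition law, and a product cobordism induces a homotopy equivalence.

\smallskip
\noindent(P2) The operator $A_\gamma$ on $C(X)$ depends additively on the class of the loop $\gamma$ in first homology modulo torsion. These operators commute, and $A_\gamma^2=0$. If the handles of $W$ are attached away from $\gamma$, then $A_\gamma$ commutes with $F_W$ and with each of its $\SpinC$ components.

\smallskip
\noindent(P3) There is a homotopy equivalence $C(X\#Z)\simeq C(X)\otimes_RC(Z)$. Under it, loops and handle attachments in one summand act on the corresponding factor.

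\smallskip
\noindent(P4) Let $S_g=\#^g(S^1\times S^2)$, with circle factors $m_1,\dots,m_g$. The complex $C(S_g)$ has a model with zero differential and with basis $\big(\prod_{i\in I}A_{m_i}\big)\theta_+$, for $I\subset\{1,\dots,g\}$. Here $\theta_+$ is the generator of top degree. Put $\theta_-=A_{m_1}\cdots A_{m_g}\theta_+$. Attaching $g$ one-handles to $S^3$ induces the map $1\mapsto\theta_+$. Attaching $2$-handles along a $0$-framed unlink with $g$ components induces the map $1\mapsto\theta_-$.

\smallskip
\noindent(P5) (\cite[Section 9]{OS-graded}.) On a rational homology cobordism from $S^3$ to itself, each $\SpinC$ structure induces the identity of $HF^-(S^3)$. Suppose next that $X$ has standard $HF^\infty$, and let $W$ be the trace of $(-1)$-surgery on a null-homologous knot in $X$. Then each $\SpinC$ structure on $W$ which is torsion on both ends induces an isomorphism on $HF^\infty$.
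\medskip

Here $HF^\infty(X)$ is \emph{standard} if, in each torsion $\SpinC$ structure, it is isomorphic to $\Lambda^*H^1(X)\otimes\F((U))$ with $H_1(X)$ acting by contraction.

Now let $M$ be a substitute for $H$, and let $Z=M\cup(-H)$. Consider the operator
$$A_M=A_{d_1}\cdots A_{d_g}:C(Z)\lra C(Z).$$
By (P2) it does not depend on the choice of the basis $d_1,\dots,d_g$ of $H_1(H)$. Its rank on $\HF(Z)$ is $r(M)$. Regarding $R=\F[[U]]$ as a complex with zero differential, we define $\delta(M)$ to be the least $k\geq0$ for which there are chain maps
$$x:R\lra CF^-(Z),\qquad y:CF^-(Z)\lra R,\qquad\text{with}\quad yA_Mx=U^k.$$
If there is no such $k$ we put $\delta(M)=\infty$. This number is a relative of the generalized correction terms of Levine and Ruberman (\cite{LR}). Setting $U=0$ shows that
\begin{equation}\label{eq:delta-r}
\delta(M)=0\quad\Longrightarrow\quad r(M)\geq1.
\end{equation}

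\section{Basic properties}

For a cobordism $P$ from $X$ to $X'$, let $\overline P$ denote $-P$, viewed as a cobordism from $X'$ to $X$. The idea of composing a cobordism with its reverse is that of \cite{Zem-ribbon}. The following lemma is a form of the formula of \cite{DLVW} for surgery on loops in a four-manifold, and we include a proof.

\begin{lem}\label{lem:double}
Let $P$ be the trace of surgery on a framed link $k_1\cup\dots\cup k_g\subset X$. There is a homotopy equivalence $J$ of $C(X)$ such that
$$F_{\overline P}F_P=J A_{k_1}\cdots A_{k_g}.$$
\end{lem}

\begin{proof}
The cobordism $P\cup\overline P$ is given by $2$-handles along the $k_i$ and along their $0$-framed meridians. Attach the handles along the meridians first. They form an unlink, and by (P3) and (P4) they induce the map $\xi\mapsto\xi\otimes\theta_-$ from $C(X)$ to $C(X\#S_g)$. Let $Q$ be the cobordism formed by the remaining handles. Their attaching circles represent the classes $k_i\pm m_i$ in $X\#S_g$, and
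$$F_{\overline P}F_P(\xi)=F_Q(\xi\otimes\theta_-)=F_QA_{m_1}\cdots A_{m_g}(\xi\otimes\theta_+).$$

If $X\#S_g$ is produced instead by $g$ one-handles, these are cancelled by the handles of $Q$. Therefore $J(\xi)=F_Q(\xi\otimes\theta_+)$ is induced by a product cobordism, and it is a homotopy equivalence.

The framed push-off of the $i$-th attaching circle of $Q$ bounds a disk in the outgoing boundary. By (P2) we get $F_Q(A_{k_i}+A_{m_i})=0$. Since the operators commute, we may replace each $A_{m_i}$ by $A_{k_i}$ in the displayed formula. This gives the lemma.
\end{proof}

We now give two conditions under which the defect vanishes, and one under which it is finite.

\begin{prop}\label{prop:ball}
Suppose that $Z(M)=\partial V$, where $H_*(V,H;\F)=0$. Let $V^\circ$ be $V$ with an open ball removed, viewed as a cobordism from $S^3$ to $Z(M)$, and put $x=F_{V^\circ}$. Then there is a chain map $y$ with $yA_Mx=1$. In particular $\delta(M)=0$.
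\end{prop}

\begin{proof}
Let $P$ be the trace of surgery on $d_1\cup\dots\cup d_g\subset Z$, with any framing. The $d_i$ form a basis of $H_1(V;\F)$, and $V$ has no higher $\F$-homology. So $V\cup P$ is an $\F$-homology ball, and
$$V^\circ\cup P\cup\overline P\cup\overline{V^\circ}$$
is an $\F$-homology cobordism from $S^3$ to itself. It has an odd number of $\SpinC$ structures, so by (P5) it induces the identity. By Lemma~\ref{lem:double} this map is $F_{\overline{V^\circ}}\,JA_Mx$. We take $y=F_{\overline{V^\circ}}\,J$.
\end{proof}

\begin{prop}\label{prop:signs}
Let $\kappa\subset H$ be a knot which can be unknotted in $H$ by changing positive crossings only, and also by changing negative crossings only. If $M$ is the $1/n$-surgery on $\kappa$, then $\delta(M)=0$.
\end{prop}

\begin{proof}
A crossing change is realized by $(\pm1)$-surgery on the boundary of a small disk which meets the knot twice, with opposite signs. The sign of the surgery is determined by the sign of the crossing. The boundary of the disk is null-homologous in the complement of the knot, so the coefficient $1/n$ is not affected.

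Read one of the two given sequences from the unknot to $\kappa$, and the other from $\kappa$ to the unknot. For one of the two ways of doing this, every step is a $(-1)$-surgery. We obtain closed manifolds
$$S_g=Z_0,\ Z_1,\ \dots,\ Z_a=Z(M),\ \dots,\ Z_b=S_g.$$
Each comes from the previous one by $(-1)$-surgery on a null-homologous knot which is disjoint from $-H$.

On each trace choose a $\SpinC$ structure which is torsion on the ends and has $c_1^2=-1$. The induced map has degree zero and commutes with the $A_{d_i}$. By (P5) and induction it is an isomorphism on $HF^\infty$. Composing these maps we get
$$CF^-(S_g)\xrightarrow{\ u\ }CF^-(Z(M))\xrightarrow{\ v\ }CF^-(S_g),$$
where $vu$ has degree zero and is injective on homology. The class $\theta_+$ is the only non-zero class in its degree, so $vu(\theta_+)=\theta_+$. Therefore $vA_Mu(\theta_+)=\theta_-$. Define $x$ by $x(1)=u(\theta_+)$, and let $y(\xi)$ be the coefficient of $\theta_-$ in $v(\xi)$.
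\end{proof}

\begin{prop}\label{prop:finite}
Suppose that there is a map $M\to H$ which is the identity on the boundary and induces an isomorphism on $H_1(\,\cdot\,;\Z)$. Then $\delta(M)$ is finite.
\end{prop}

\begin{proof}
The maps from $H_1(\partial H)$ to $H_1(M)$ and to $H_1(H)$ are onto and have the same kernel. So $H_1(Z)$ is free with basis $d_1,\dots,d_g$. The induced map $Z\to H\cup(-H)=S_g$ is then an isomorphism on $H^1$, and the triple cup product of $Z$ vanishes. A closed three-manifold with vanishing triple cup product has standard $HF^\infty$ (\cite{Lid}, in the form given in \cite[Section 3]{LR}). Hence $A_M$ is non-zero on $HF^\infty(Z)$.

Choose a cycle $x(1)\in CF^-(Z)$ such that the class of $A_Mx(1)$ is not $U$-torsion. Up to homotopy, $CF^-(Z)$ is a finite direct sum of copies of $R$ and of complexes $R\xrightarrow{U^k}R$. The projection $y$ to one of the copies of $R$ satisfies $yA_Mx\neq0$. After multiplying $y$ by a unit, this element is a power of $U$.
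\end{proof}

\section{Gluing along surfaces I}

Let $M$ be a substitute for $H$, and put
$$Y_0=N\cup H,\qquad Y_1=N\cup M,\qquad Z=M\cup(-H).$$
The base point, and the knot $K$ if there is one, lie in $N$. Write $H$ as the union of a ball and $g$ one-handles. Denote its core circles by $c_1,\dots,c_g$ in $Y_0$, and by $d_1,\dots,d_g$ in $Z$.

Attach $H\times[0,1]$ to the top of $(Y_0\sqcup Z)\times[0,1]$, gluing one end to $H\subset Y_0$ and the other end to $-H\subset Z$. The new top boundary is
$$N\cup(\partial H\times[0,1])\cup M=Y_1.$$
The product of the ball with $[0,1]$ is a four-dimensional $1$-handle, which joins $Y_0$ and $Z$ to form $Y_0\#Z$. The product of the $i$-th one-handle with $[0,1]$ is a $2$-handle, whose attaching circle represents $c_i-d_i$. These $g$ two-handles form a cobordism $P$ from $Y_0\#Z$ to $Y_1$.

For $I\subset\{1,\dots,g\}$ we write $A_{c_I}=\prod_{i\in I}A_{c_i}$, and similarly for $A_{d_I}$. We denote the complement of $I$ by $I'$.

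\begin{prop}\label{prop:gluing}
Let $E$ be a finitely generated free $R$-module with zero differential. Let $x:E\to C(Z)$ and $y:C(Z)\to E$ be chain maps, and put
$$\Phi=F_P\circ(1\otimes x):C(Y_0)\otimes E\lra C(Y_1).$$
Then $\Phi$ commutes with the action of $H_1(N)$, and there is a chain map $\Psi:C(Y_1)\to C(Y_0)\otimes E$ such that
\begin{equation}\label{eq:gluing}
\Psi\Phi=1\otimes(yA_Mx)+\sum_{I\neq\emptyset}A_{c_I}\otimes(yA_{d_{I'}}x).
\end{equation}
If $yA_Mx$ is the identity, then $\Phi$ has a left homotopy inverse.
\end{prop}

\begin{proof}
The handles of $P$ are attached away from $N$, so the first claim follows from (P2) and (P3). By Lemma~\ref{lem:double} and (P3),
$$J^{-1}F_{\overline P}F_P=\prod_{i=1}^g\big(A_{c_i}\otimes1+1\otimes A_{d_i}\big)$$
on $C(Y_0)\otimes C(Z)$. Put $\Psi=(1\otimes y)J^{-1}F_{\overline P}$. Expanding the product gives \eqref{eq:gluing}.

Let $\nu$ denote the sum over $I\neq\emptyset$ in \eqref{eq:gluing}. Every term of $\nu^{g+1}$ contains some $A_{c_i}$ twice, so $\nu^{g+1}=0$ by (P2). If $yA_Mx=1$, then $\Psi\Phi=1+\nu$ is a homotopy equivalence.
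\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work over $\F$, where a complex is homotopy equivalent to its homology. Let $E=\F^{r(M)}$. By the definition of $r(M)$ there are chain maps $x:E\to\CF(Z)$ and $y:\CF(Z)\to E$ with $yA_Mx=1$. Proposition~\ref{prop:gluing}, for $\CF$ and for $\CFK$, gives the two injections.

To see that $r(M)$ is optimal take $N=-H$. Then $N\cup H=S_g$ and $N\cup M=Z$. By (P4) the generator of $\Lambda^gH_1(N)$ acts on $\HF(S_g)^{\oplus r}$ with rank $r$. If this module injects equivariantly into $\HF(Z)$, the same element acts on $\HF(Z)$ with rank at least $r$. So $r\leq r(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spine}]
We use a path of base points of the form $\{w\}\times[0,1]\subset N\times[0,1]$. Let $M$ be the closure of the complement of $N\times\{1\}$ in $Y_1$. Let $V$ be the closure of the complement of $N\times[0,1]$ in $W$. Then $\partial V=Z(M)$, and by excision
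$$H_*(V,H;\F)\cong H_*(W,Y_0;\F)=0.$$

Absorbing $N\times[0,1]$ into a collar of $Y_0$, we see that $W$ is obtained from $Y_0\times[0,1]$ by attaching $V$ along $H\times\{1\}$. Insert a copy of $H\times[0,1]$ between these two pieces, and divide it into handles as above. This gives
$$W\cong\big((Y_0\times[0,1])\,\natural\,V\big)\cup P.$$
The first piece is obtained by attaching the handles of $V^\circ$ to the second summand of $Y_0\#S^3$. By (P3) it induces $1\otimes x$, where $x=F_{V^\circ}$. Thus $F_W$ is the map $\Phi$ of Proposition~\ref{prop:gluing}, with $E=R$.

By Proposition~\ref{prop:ball} we can choose $y$ with $yA_Mx=1$. So $F_W$ has a left homotopy inverse in each of the three theories. The statement for $HF^+$ follows from the one for $CF^-$ by tensoring with $\F((U))/\F[[U]]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Part (1) follows from Theorem~\ref{thm:main}, Propositions~\ref{prop:ball} and \ref{prop:signs}, and \eqref{eq:delta-r}.

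For part (2), note that $M$ is the complement of a genus $g$ handlebody in a homology sphere, so $H_1(M)\cong\Z^g$. The map $H_1(M)\to H_1(H)$ is onto, because $f$ is the identity on $\partial M$. It is therefore an isomorphism, and $\delta=\delta(M)$ is finite by Proposition~\ref{prop:finite}.

Since $H_1(Y_0)=0$, the operators $A_{c_i}$ vanish. Choosing $x$ and $y$ as in the definition of $\delta$, we find that \eqref{eq:gluing} reads $\Psi\Phi=U^\delta$. We now argue as is done for knots in \cite{AE,JMZ}. Let $T_i$ be the torsion submodule of $HF^-(Y_i)$, and let $t_i$ be the number of its cyclic summands, so that $\dim\HF(Y_i)=1+2t_i$. The module $U^\delta T_0$ is a quotient of the submodule $\Phi(T_0)\subset T_1$. Since $\F[[U]]$ is a principal ideal domain, $U^\delta T_0$ can be generated by $t_1$ elements. On the other hand its minimal number of generators is $t_0-s$. Hence $t_1\geq t_0-s$.
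\end{proof}

\section{Gluing along surfaces II}

In this section we prove Theorem~\ref{thm:link}. We first recall what we need from \cite[Theorems 1.1, 1.2, 1.7 and Section 4]{HRW}. A manifold $N$ with torus boundary determines a finite collection of closed curves with local systems in the once punctured torus $\partial N\setminus\{z\}$. Let $\Gamma(N)$ be the collection in which each curve is repeated as many times as the dimension of its local system. For a solid torus it is a single simple curve, the meridian. Write $i(\,\cdot\,,\cdot\,)$ for the geometric intersection number in the punctured torus, summed over pairs of components. Then
\begin{equation}\label{eq:pairing}
\dim\HF(N\cup N')\geq i\big(\Gamma(N),\Gamma(N')\big),
\end{equation}
with equality if no component of one collection is parallel to a component of the other. Here the tori are identified by the gluing map composed with the elliptic involution, which does not affect slopes.

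Moreover, every component of $\Gamma(N)$ is null-homologous in $N$. If a component is parallel to the slope $\sigma$, it follows that $b_1(N(\sigma))=b_1(N)>0$. Consequently
\begin{equation}\label{eq:filling}
\dim\HF(N(\sigma))=i(\Gamma(N),\sigma)\qquad\text{whenever } b_1(N(\sigma))=0.
\end{equation}

The next lemma extracts a simple multicurve from an arbitrary collection of curves. It is of the type of Schrijver's theorems on circuits in graphs on the torus (\cite{Sch}). We write $\Delta$ for the distance between slopes.

\begin{lem}\label{lem:menger}
Let $\Gamma$ and $\Gamma'$ be finite collections of closed curves in a once punctured torus, and let $\lambda$ be a slope with $i(\Gamma,\lambda)>0$. There are a slope $\sigma$ and an integer $m\geq1$ such that
$$m\,\Delta(\sigma,\lambda)=i(\Gamma,\lambda)\qquad\text{and}\qquad m\,i(\sigma,\Gamma')\leq i(\Gamma,\Gamma').$$
\end{lem}

\begin{proof}
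Put $e=i(\Gamma,\lambda)$. By perturbing hyperbolic geodesics, and moving peripheral curves into the cusp, we may assume that $\lambda$ is simple, that all the curves are in general position, and that any two of them intersect minimally. Cut the torus along $\lambda$. Then $\Gamma$ becomes a graph in a punctured annulus. Its vertices are the double points, together with $e$ end points on the left boundary circle and $e$ end points on the right one.

We claim that the graph contains $e$ edge-disjoint paths from left to right. If not, by Menger's theorem there is a set $B$ of vertices, containing all the left end points and no right end point, such that fewer than $e$ edges have exactly one end in $B$. Take a thin regular neighborhood of the union of the left boundary circle, the set $B$, and the edges with both ends in $B$. Its frontier avoids the puncture, meets $\Gamma$ in fewer than $e$ points, and separates the two boundary circles. So one component of the frontier is a simple closed curve of slope $\lambda$. In a once punctured torus, simple closed curves of the same slope are isotopic. This contradicts $i(\Gamma,\lambda)=e$, and proves the claim.

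The $e$ paths use all the end points. Orient them from left to right and glue the annulus back. They join to form oriented closed curves, which use each edge of $\Gamma$ at most once. At each double point which is visited twice, reconnect the two incoming edges to the two outgoing edges without a crossing. We obtain an embedded oriented multicurve $S$, which has algebraic intersection number $\pm e$ with $\lambda$ and meets $\Gamma'$ in at most $i(\Gamma,\Gamma')$ points.

Write the homology class of $S$ in the closed torus as $m\sigma$, with $\sigma$ primitive and $m\geq1$. Then $m\Delta(\sigma,\lambda)=e$. Since $S$ is embedded, at least $m$ of its components have slope $\sigma$. This gives the inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:link}]
Let $X$ be the exterior of $L$. Its first homology is freely generated by the meridians, and the longitudes are null-homologous in it. By the Mayer--Vietoris sequence, for any manifolds $N'_i$ with torus boundary we have
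\begin{equation}\label{eq:homology}
H_1(X\cup N'_1\cup\dots\cup N'_n)\cong\bigoplus_{i=1}^nH_1\big(N'_i(\lambda_i)\big).
\end{equation}

We replace the $N_i$ by solid tori, one at a time. Suppose that slopes $\sigma_i\neq\lambda_i$ have been chosen for $i<j$. Let $X_j$ be obtained from $X$ by filling the first $j-1$ boundary tori along these slopes and attaching $N_{j+1},\dots,N_n$. It has one boundary torus. By \eqref{eq:filling},
$$i(\Gamma(N_j),\lambda_j)=\dim\HF(Y_j)>0.$$
Apply Lemma~\ref{lem:menger} to $\Gamma(N_j)$, $\Gamma(X_j)$ and $\lambda_j$. We get a slope $\sigma_j\neq\lambda_j$ and an integer $m_j$ with
$$m_j\,\Delta(\sigma_j,\lambda_j)=\dim\HF(Y_j).$$
By \eqref{eq:homology}, $X_j(\sigma_j)$ is a rational homology sphere. So \eqref{eq:pairing}, the lemma and \eqref{eq:filling} give
$$\dim\HF(X_j\cup N_j)\geq m_j\,i\big(\sigma_j,\Gamma(X_j)\big)=m_j\dim\HF\big(X_j(\sigma_j)\big).$$

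We have $X_1\cup N_1=Y$, and $X_j(\sigma_j)=X_{j+1}\cup N_{j+1}$ for $j<n$. By \eqref{eq:homology}, the first homology of $X_n(\sigma_n)$ has order $\prod_j\Delta(\sigma_j,\lambda_j)$, and this order is a lower bound for the dimension of $\HF(X_n(\sigma_n))$. Therefore
$$\dim\HF(Y)\geq\prod_{j=1}^nm_j\,\Delta(\sigma_j,\lambda_j)=\prod_{j=1}^n\dim\HF(Y_j).$$
This completes the proof.
\end{proof}

\section{Examples}

Knots which satisfy the hypothesis of Proposition~\ref{prop:signs} are easy to construct. The simplest is the figure-eight knot in a ball. Its $(\pm1)$-surgery changes the Rokhlin invariant, so the homology spheres compared in Theorem~\ref{thm:degree}(1) need not be homology cobordant.

For examples which involve the whole handlebody, start with an unknot $O$ in a ball in $H$, and with two disjoint arcs $a$ and $b$ whose ends lie on $O$. Assume that $O\cup a$ and $O\cup b$ are planar graphs. Let $a$ send out any number of thin fingers, which travel along arbitrary paths in $H$ and hook around $b$. After deleting either arc we still have a graph isotopic to a planar one. Now perform crossing changes of opposite signs along $a$ and $b$, each framed so that it is nugatory when performed alone. The resulting knot is unknotted by undoing either change.

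The next example shows what may happen when $r(M)=0$. Let $T$ be the right-handed trefoil, let $\overline T$ be its mirror image, and let $p\geq5$ be odd. Pinching the exterior of $T$ to a solid torus gives a degree one map
$$Y_1=S^3_p(\overline T\#T)\lra Y_0=S^3_p(\overline T),$$
which is an isomorphism on homology. Both knots are alternating, and their complexes are known (\cite{OS-alt,Pet}). That of $\overline T\#T$ is the sum of a single generator and of two squares, centered in Alexander gradings $1$ and $-1$. The large surgery formula (\cite{OS-knot,Ras}) gives the following dimensions in the $\SpinC$ structures $[s]\in\Z/p\Z$:
$$\begin{array}{c|ccc}
 & s=0 & s=\pm1 & \text{other }s\\ \hline
\dim\HF(Y_0,[s]) & 3 & 1 & 1\\
\dim\HF(Y_1,[s]) & 1 & 3 & 1
\end{array}$$
The totals are $p+2$ and $p+4$, in agreement with \eqref{eq:question}. But $[0]$ is the only self-conjugate $\SpinC$ structure on either manifold, and there the inequality is reversed. Thus there is no injection $\HF(Y_0)\to\HF(Y_1)$, and no spectral sequence from $\HF(Y_1)$ to $\HF(Y_0)$, which respects the $\SpinC$ structures together with their conjugation.

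Finally, the assumption on the $Y_i$ in Theorem~\ref{thm:link} cannot be dropped. Let $L$ be the Borromean rings, and let $N_i$ be the solid torus with meridian $\lambda_i$. Then $Y=T^3$ has $\dim\HF(Y)=6$ (\cite{OS-graded}), while each $Y_i$ is $S^1\times S^2$ and the product is $8$.

\section{Gluing and genus bounds}

We close with the applications to the genus of a knot and to the Heegaard genus.

\begin{proof}[Proof of Theorem~\ref{thm:tangle}]
Let $B$ be the ball. The exterior $H$ of $T_0$ in $B$ is a handlebody, since $T_0$ is trivial. Its complement $N$ is the union of the closure of $S^3\setminus B$ and a tubular neighborhood of $T_0$, and it contains $K_0$.

The concordance of tangles consists of disjoint rectangles in $B\times[0,1]$. The normal bundle of each rectangle is trivialized along the bottom and the two vertical sides, and this trivialization extends over the rectangle. So the neighborhoods of the rectangles, together with $(S^3\setminus B)\times[0,1]$, form a copy of $N\times[0,1]$ in $S^3\times[0,1]$. In this copy, $K_0\times[0,1]$ is a concordance from $K_0$ to $K_1$.

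By Theorem~\ref{thm:spine} the concordance induces an injection on $\HFK$. This map preserves the Alexander and Maslov gradings (\cite{JM}). The genus of a knot is the largest Alexander grading in which $\HFK$ is non-zero (\cite{OS-genus}), so $g(K_0)\leq g(K_1)$.
\end{proof}

The same proof applies to any concordance from $K_0$ which extends to a neighborhood of the union of $K_0$ with a system of unknotting tunnels.

\begin{proof}[Proof of Theorem~\ref{thm:heegaard}]
Write $Z=M\cup(-H)$, where both $M$ and $H$ are handlebodies of genus $g$. The classes $d_1,\dots,d_g$ generate $H_1(Z)$, so the hypothesis says that $r(M)\geq1$. By (P2) the $d_i$ are then linearly independent modulo torsion, and $H_1(Z)\cong\Z^g$.

Choose $\xi\in\HF(Z)$ with $A_M\xi\neq0$. Every non-zero ideal of $\Lambda=\Lambda^*H_1(Z;\F)$ contains $d_1\wedge\dots\wedge d_g$. So $\xi$ generates a free $\Lambda$-submodule, which has dimension $2^g$. On the other hand, Theorem~\ref{thm:main} with $N=-M$ gives
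$$\dim\HF(Z)=\dim\HF\big((-M)\cup H\big)\leq\dim\HF\big((-M)\cup M\big)=2^g.$$
Hence $\HF(Z)$ is a free $\Lambda$-module of rank one. Hedden and Ni proved that a manifold with this property is the connected sum of $\#^g(S^1\times S^2)$ with a homology sphere (\cite{HN}). Heegaard genus is additive under connected sum, so the homology sphere has genus zero and is $S^3$.
\end{proof}

\end{document}
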